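\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\Lat}[1]{\mathrm{Lat}(#1)}
\newcommand{\Alg}[1]{\mathrm{Alg}(#1)}

\begin{document}

\title{Transitive lattices and intersections of nest algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A lattice of subspaces of a Hilbert space is transitive if only the scalar operators leave all its members invariant. Halmos asked how small such a lattice can be. We prove that three proper subspaces suffice, which is the least possible number. More generally, every finite lattice is isomorphic to a subspace lattice, and it is isomorphic to a transitive one if and only if its order does not force the presence of a rank one operator. In that case the lattice imposes no restriction on its algebra: for every separably acting unital weak* closed algebra $A$, some realization of the lattice has algebra $A\otimes I$. We also determine the families of nests with this property. In particular, every such $A\otimes I$ is the intersection of two continuous nest algebras.
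\end{abstract}

\maketitle

\section{Introduction}

A nest algebra is determined to a large extent by the order type of its nest. Eleftherakis proved that two nest algebras are weak* Morita equivalent exactly when their nests are isomorphic \cite{ele3}, and that two CSL algebras are spatially Morita equivalent exactly when their lattices are isomorphic \cite{ele}. In \cite{ele4} he showed that a continuous surjective nest homomorphism $\theta$ implements a bimodule $Op(\theta)$ which is weak* rigged in the sense of Blecher and Kashyap \cite{bk2}. He showed there also that synthesis, and the weak* density of the compact operators, pass along continuous surjective homomorphisms of CSLs. In all these results the projections commute. We ask what an abstract lattice says about its algebra when they do not.

One piece of information survives: by the work of Ringrose \cite{rin} and Longstaff \cite{lon}, the rank one operators of the algebra can be read from the order. Halmos's problem on transitive lattices \cite{hal} tests whether anything else does. A subspace lattice is \emph{transitive} if its algebra consists of the scalars, and the problem is to find how small it can be. Harrison, Radjavi and Rosenthal \cite{hrr} found an example with five proper elements, and two proper elements are never enough. The cases of three and four were studied by Hadwin, Longstaff and Rosenthal \cite{hlr} and, as far as we know, have remained open. A weaker question, discussed by Enomoto and Watatani \cite{ew}, is whether three subspaces of an infinite dimensional Hilbert space can form an indecomposable system.

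In this paper we solve Halmos's problem, and we decide for every countable lattice whether it has a transitive realization. The rank one operators turn out to be the only obstruction. When they are absent, the algebra can be prescribed at will.

The paper is arranged as follows. In Section 2 we fix a countable ordered set $S$ and a unital weak* closed algebra $A$ on a separable Hilbert space. We study the order preserving maps from $S$ into $\Lat{A\otimes I}$, where $I$ is the identity of $\ell^2$. We prove that a generic such map, in the sense of Baire category, preserves joins and meets, and we compute its algebra (Theorems \ref{embed} and \ref{generic}).

In Section 3 we characterize the countable lattices with a transitive realization (Theorem \ref{main}), and the finite families of nests with the analogous property (Theorem \ref{nests}). Among the consequences are the following.

(i) There are three pairwise complementary subspaces of $\ell^2$ which are simultaneously invariant only under the scalars.

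(ii) Every $A\otimes I$ is the algebra of three pairwise complementary subspaces.

(iii) Every $A\otimes I$ is the intersection of two continuous nest algebras.

(iv) Every countable lattice embeds in the projection lattice of $B(\ell^2)$.

Section 4 contains examples. In Section 5 we return to the bimodules $Op(\theta)$. We prove that every separably acting weak* closed bimodule is, after ampliation, implemented by an isomorphism between two lattices with five elements.

The proofs rest on a contrast. The unit ball of the algebra of a family of subspaces depends upper semicontinuously on the family, and so it depends continuously at a generic point. Joins and meets, on the other hand, are very discontinuous. After a perturbation which is small in the strong operator topology, a meet of joins of the given subspaces can be made to approximate any subspace that the rank one operators allow.

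Several ingredients have predecessors. The use of points of continuity of a semicontinuous map is classical \cite{fort}. Embedding a lattice by successively adjoining witnesses for its joins goes back to Whitman \cite{whi} and J\'onsson \cite{jon}. Statement (ii) is a Hilbert space counterpart of Brenner's realization of algebras by five subspaces of a vector space \cite{bre}. For the bare existence of a transitive pair of nests, compare \cite{hlr}.

\medskip

We now fix the terminology. We refer to \cite{dav} for nest algebras. Hilbert spaces are complex and nonzero, and we identify a closed subspace with its projection. Two subspaces are \textbf{complementary} if their meet is $0$ and their join is $I$; their algebraic sum need not be closed. A subspace is \textbf{proper} if it differs from $0$ and $I$. For a set $\cl L$ of projections and a set $A$ of operators we write
$$\Alg{\cl L}=\{x: L^\bot xL=0\;\;\forall L\in\cl L\},\qquad \Lat{A}=\{L: L^\bot xL=0\;\;\forall x\in A\}.$$
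Algebras of the form $\Alg{\cl L}$ are called \textbf{reflexive}, and they satisfy $B=\Alg{\Lat{B}}$. A \textbf{nest} is a strongly closed chain of projections containing $0$ and $I$. On a separable space a nest is compact and metrizable in the strong operator topology, which coincides with its order topology. A \textbf{jump} of a nest is a pair $M<N$ with no element in between. A nest without jumps is \textbf{continuous}. Nests are \textbf{isomorphic} if they are order isomorphic. The closed unit ball of a normed space $X$ is $Ball(X)$.

All our ordered sets $S$ have a least element $0$ and a greatest element $1$, with $0\neq 1$.

\begin{definition}
A \textbf{representation} of $S$ on $H$ is an order preserving map $P$ from $S$ to the projections of $H$ with $P(0)=0$ and $P(1)=I$. We write $\Alg{P}$ for $\Alg{P(S)}$, and call $P$ \textbf{transitive} if $\Alg{P}=\mathbb C I$. If $S$ is a lattice, a \textbf{realization} of $S$ is an injective representation which preserves finite joins and meets.
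\end{definition}

\begin{definition}
A pair $(c,d)$ of elements of $S$ is a \textbf{dividing pair} if $c\neq 0$, $d\neq 1$, and every $s\in S$ satisfies $s\geq c$ or $s\leq d$.
\end{definition}

In the notation of \cite{lon}, a complete lattice has no dividing pair exactly when $c_-=1$ for all $c\neq 0$, where $c_-=\vee\{s: s\not\geq c\}$.

We shall use three known facts.

\begin{lemma}\label{rankone}\cite{rin,lon}
Let $P$ be a representation of $S$ on $H$ and let $(c,d)$ be a dividing pair. Then $P(c)B(H)P(d)^\bot\subset\Alg{P}$. A projection $Z$ is invariant under $P(c)B(H)P(d)^\bot$ if and only if $P(c)\leq Z$ or $Z\leq P(d)$.
\end{lemma}

Indeed, an operator in this space has range in $P(s)$ if $s\geq c$, and it annihilates $P(s)$ if $s\leq d$. The second assertion is seen by testing on rank one operators.

\begin{theorem}\label{ampl}
If $A\subset B(K)$ is a unital weak* closed algebra, then the algebra $A\otimes I$ on $K\otimes\ell^2$ is reflexive.
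\end{theorem}

We recall the reason. An operator which leaves all the subspaces $K\otimes M$ invariant has the form $x\otimes I$. If $x\notin A$, there are $\xi,\eta\in K\otimes \ell^2$ with $\eta\perp (A\otimes I)\xi$ and $\langle (x\otimes I)\xi,\eta\rangle\neq 0$. Then $x\otimes I$ does not leave the closure of $(A\otimes I)\xi$ invariant.

\begin{theorem}\label{baire} (Baire; see also \cite{fort})
An upper semicontinuous real function on a complete metric space is continuous at every point of a dense $G_\delta$ set.
\end{theorem}

\section{Generic representations}

Throughout this section $S$ is a countable ordered set and $A$ is a unital weak* closed algebra on a separable Hilbert space $K$. We put
$$H=K\otimes\ell^2,\qquad B=A\otimes I.$$
Let $\cl X=\cl X(S,A)$ be the set of representations of $S$ on $H$ with values in $\Lat{B}$, with the topology of pointwise strong convergence. The projections of $H$ form a complete separable metric space in the strong topology, and $\cl X$ is a nonempty closed subset of a countable power of this space. So the Baire category theorem holds in $\cl X$. We say that a \textbf{generic} $P\in\cl X$ has a property if the property holds on a dense $G_\delta$ set. Countably many generic properties hold simultaneously for a generic $P$.

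We shall construct perturbations on a larger space and then move them back to $H$. Let $V$ be a separable Hilbert space with a distinguished unit vector $e$, and let
$$j:H\rightarrow H\otimes V,\qquad j\xi=\xi\otimes e.$$

\begin{definition}
Let $P\in\cl X$, let $F\subset S$ be finite and let $\delta>0$. An \textbf{$(F,\delta)$-extension} of $P$ is a representation $Q$ of $S$ on some $H\otimes V$, with values in $\Lat{B\otimes I}$, such that
$$\|Q(s)j-jP(s)\|\leq\delta\qquad\forall s\in F.$$
\end{definition}

Given $V$ and $e$, choose unitaries $\ell^2\rightarrow\ell^2\otimes V$, the $n$th of which agrees with $\zeta\mapsto\zeta\otimes e$ on the first $n$ basis vectors. Tensoring with the identity of $K$ gives unitaries $w_n:H\rightarrow H\otimes V$ such that
$$w_nb=(b\otimes I)w_n\quad\forall b\in B,\qquad w_n\rightarrow j\;\text{ strongly}.$$
For an extension $Q$ we write $Q_n(s)=w_n^*Q(s)w_n$. Then $Q_n\in\cl X$. If $L$ and $Z$ are projections on $H\otimes V$ and $H$ respectively, then
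\begin{equation}\label{back}
\|(w_n^*Lw_n-Z)\xi\|=\|Lw_n\xi-w_nZ\xi\|\longrightarrow\|(Lj-jZ)\xi\|\qquad\forall \xi\in H.
\end{equation}

\begin{lemma}\label{near}
Let $\cl U$ be a neighbourhood of $P$ in $\cl X$. There are a finite set $F\subset S$ and $\delta>0$ such that every $(F,\delta)$-extension $Q$ of $P$ satisfies $Q_n\in\cl U$ for all large $n$.
\end{lemma}
\textbf{Proof} There are a finite set $F$, finitely many unit vectors $\xi_i$ and $\delta>0$ such that $\cl U$ contains every $P'\in\cl X$ with $\|(P'(s)-P(s))\xi_i\|<2\delta$ for all $s\in F$ and all $i$. Apply (\ref{back}) with $L=Q(s)$ and $Z=P(s)$. $\qquad\Box$

\medskip

The conclusion persists if $F$ is enlarged or $\delta$ is decreased. We shall always assume that $0,1\in F$. The next lemma contains the main construction.

\begin{lemma}\label{key}
Let $P\in\cl X$, $Z\in\Lat{B}$ and $\delta>0$, and let $F\subset S$ be a finite set containing $0$ and $1$. Let $C,D$ be nonempty subsets of $F$ and let $\beta:C\times D\rightarrow S\setminus\{1\}$ be a map. Assume that
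\begin{equation}\label{hypD}
Z\leq P(s)\quad\forall s\in F\setminus D,\qquad\quad \beta(c,d)\not\leq d\quad\forall (c,d)\in C\times D.
\end{equation}
Then there is an $(F,\delta)$-extension $Q$ of $P$ for which the projections
$$J_c=\bigvee_{d\in D}Q(\beta(c,d))\quad (c\in C),\qquad\quad L=\bigwedge_{c\in C}J_c$$
have the following properties.

(i) $LjZ=jZ$.

(ii) $Lj=jZ$, provided that also
\begin{equation}\label{hypC}
P(s)\leq Z\quad\forall s\in F\setminus C,\qquad\quad \beta(c,d)\not\geq c\quad\forall (c,d)\in C\times D.
\end{equation}
\end{lemma}
\textbf{Proof} Let $V$ have an orthonormal basis consisting of $e$, of vectors $e_r$ for $r\in F$, and of vectors $e_{c,d}$ for $(c,d)\in C\times D$. Let $m$ be the cardinality of $D$ and put $t=\delta/(1+|C|^{1/2})$. We define
$$u_r=e+te_r,\qquad v_{c,d}=e_{c,d}+\frac1m\Big(te-\sum_{d'\in D}e_{c,d'}\Big).$$
Put $Q(1)=I$. For $s\neq 1$, let $Q(s)$ be the closed span of the subspaces
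\begin{equation}\label{gens}
P(r)H\otimes u_r\quad (r\in F,\; r\leq s),\qquad\quad ZH\otimes v_{c,d}\quad(\beta(c,d)\leq s).
\end{equation}
These subspaces are invariant under $B\otimes I$, and $Q$ is order preserving. By (\ref{hypD}) the map $\beta$ does not take the value $0$. Hence $Q(0)=0$, and $Q$ is a representation.

We check that $Q$ is an $(F,\delta)$-extension. There is nothing to prove for $s=1$, so let $s\in F\setminus\{1\}$. If $\xi\in P(s)H$, then $\xi\otimes u_s$ lies in $Q(s)$ and has distance $t\|\xi\|$ from $j\xi$. Thus
$$\|Q(s)^\bot jP(s)\|\leq t.$$
Now let $\eta\perp P(s)H$. Then $\eta\perp P(r)H$ for all $r\leq s$. If $s\notin D$, then also $\eta\perp ZH$, and so $Q(s)j\eta=0$. If $s\in D$, put
$$f=e+t\sum_{c\in C}e_{c,s}.$$
For $d\neq s$ we have $\langle v_{c,d},f\rangle=t/m-t/m=0$. The vectors $v_{c,s}$ do not occur in (\ref{gens}), because $\beta(c,s)\not\leq s$. Therefore $\eta\otimes f$ is orthogonal to $Q(s)$, and its distance from $j\eta$ is $t|C|^{1/2}\|\eta\|$. In both cases
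$$\|Q(s)jP(s)^\bot\|\leq t|C|^{1/2}.$$
Since $Q(s)j-jP(s)=Q(s)jP(s)^\bot-Q(s)^\bot jP(s)$, this operator has norm at most $\delta$.

(i) For each $c\in C$, the subspace $J_c$ contains $ZH\otimes v_{c,d}$ for all $d\in D$, and $\sum_{d}v_{c,d}=te$. Hence $J_c$ contains $ZH\otimes e$. So does $L$.

(ii) Assume (\ref{hypC}) and let $\eta\perp ZH$. By (i) it suffices to prove that $\eta\otimes e$ is orthogonal to $L$.

Since $\beta$ omits the value $1$, each $J_c$ is spanned by subspaces of the two types in (\ref{gens}). The subspace $P(c)H\otimes u_c$ is not one of those used for $J_c$, because $c\not\leq\beta(c,d)$ for all $d$. It follows that $\eta\otimes e_c$ is orthogonal to $J_c$, and hence to $L$, for every $c\in C$. Put
$$g=e-\frac1t\sum_{c\in C}e_c.$$
If $r\in C$, then $g\perp u_r$. If $r\in F\setminus C$, then $P(r)\leq Z$, and so $\eta\perp P(r)H$. Also $\eta\perp ZH$. Thus $\eta\otimes g$ is orthogonal to all the subspaces in (\ref{gens}), and hence to $L$. Consequently
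$$\eta\otimes e=\eta\otimes g+\frac1t\sum_{c\in C}\eta\otimes e_c$$
is orthogonal to $L$. $\qquad\Box$

\medskip

Part (i) of the lemma shows that generic representations respect the lattice operations.

\begin{theorem}\label{embed}
(i) For a generic $P\in\cl X$, we have $P(a)\not\leq P(a')$ whenever $a\not\leq a'$.

(ii) If $T\subset S$ has a least upper bound $a$, then $P(a)=\vee_{s\in T}P(s)$ for a generic $P\in\cl X$.

(iii) If $T\subset S$ has a greatest lower bound $a$, then $P(a)=\wedge_{s\in T}P(s)$ for a generic $P\in\cl X$.

In particular, if $S$ is a lattice, then a generic $P\in\cl X$ is a realization of $S$.
\end{theorem}
\textbf{Proof} (i) Fix $a\not\leq a'$. The set of $P$ with $P(a)\not\leq P(a')$ is open. To see that it is dense, let $P\in\cl X$ and $V=\mathbb C^2$. Let $Q(s)$ be the subspace $(P(s)H\otimes e)\oplus(H\otimes e^\bot)$ if $s\geq a$, and $P(s)H\otimes e$ otherwise. This is an $(F,\delta)$-extension of $P$ for all $F$ and $\delta$, and $Q(a)\not\leq Q(a')$. Now use Lemma \ref{near}. There are only countably many pairs $a,a'$.

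(ii) The equality holds for all $P$ if $a=0$ or $1\in T$, so we exclude these cases. For $\xi\in H$ and $\varepsilon>0$, let $\cl O(\xi,\varepsilon)$ be the set of $P\in\cl X$ such that
$$\Big\|P(a)\xi-\sum_{i=1}^pP(s_i)\xi_i\Big\|<\varepsilon$$
for some $p$, some $s_i\in T$ and some $\xi_i\in H$. This set is open. We show that it meets every neighbourhood $\cl U$ of every $P\in\cl X$.

Choose $F$ and $\delta$ by Lemma \ref{near}, with $a\in F$ and $\delta\|\xi\|<\varepsilon$. Put
$$Z=P(a),\qquad C=\{1\},\qquad D=\{d\in F: d\not\geq a\}.$$
Then $0\in D$. No $d\in D$ is an upper bound of $T$, so we can choose $\beta(1,d)\in T$ with $\beta(1,d)\not\leq d$. Lemma \ref{key}(i) gives an $(F,\delta)$-extension $Q$ and a projection $L\leq\vee_{s\in T}Q(s)$ with $L^\bot jP(a)=0$. The distance from $Q_n(a)\xi$ to $\vee_{s\in T}Q_n(s)$ is at most $\|L^\bot Q(a)w_n\xi\|$, and this number converges to
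$$\|L^\bot Q(a)j\xi\|=\|L^\bot(Q(a)j-jP(a))\xi\|\leq\delta\|\xi\|<\varepsilon.$$
Hence $Q_n\in\cl U\cap\cl O(\xi,\varepsilon)$ for large $n$.

If $P$ belongs to $\cl O(\xi,1/k)$ for all $k$ and all $\xi$ in a countable dense set, then $P(a)\leq\vee_{s\in T}P(s)$. The reverse inequality always holds.

(iii) The map $P\mapsto P^\bot$ is a homeomorphism of $\cl X(S,A)$ onto $\cl X(S^{op},A^*)$. Here $S^{op}$ is $S$ with the reverse order and $A^*$ is the algebra of adjoints. So (iii) follows from (ii). $\qquad\Box$

\medskip

We turn to the algebra of a generic representation. For $\xi,\eta\in H$ and $P\in\cl X$ we define
$$\rho_{\xi,\eta}(P)=\sup\{|\langle x\xi,\eta\rangle|: x\in Ball(\Alg{P})\}.$$

\begin{lemma}\label{cont}
There is a dense $G_\delta$ set $\cl G\subset\cl X$ such that all the functions $\rho_{\xi,\eta}$ are continuous at every point of $\cl G$.
\end{lemma}
\textbf{Proof} Suppose that $P_n\rightarrow P$ in $\cl X$ and that $x_n\in Ball(\Alg{P_n})$ converges to $x$ in the weak operator topology. For $s\in S$ and $\zeta,\zeta'\in H$,
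$$\langle xP(s)\zeta,P(s)^\bot\zeta'\rangle=\lim_n\langle x_nP_n(s)\zeta,P_n(s)^\bot\zeta'\rangle=0,$$
since the vectors $P_n(s)\zeta$ and $P_n(s)^\bot\zeta'$ converge in norm. So $x\in Ball(\Alg{P})$. As $Ball(B(H))$ is sequentially compact in the weak operator topology, it follows that $\limsup_n\rho_{\xi,\eta}(P_n)\leq\rho_{\xi,\eta}(P)$.

By Theorem \ref{baire} there is a dense $G_\delta$ set $\cl G$ at whose points $\rho_{\xi,\eta}$ is continuous for all $\xi,\eta$ in a countable dense subset of $H$. The estimate
$$|\rho_{\xi,\eta}(P)-\rho_{\xi',\eta'}(P)|\leq\|\xi-\xi'\|\|\eta\|+\|\xi'\|\|\eta-\eta'\|$$
is uniform in $P$, so the continuity extends to all $\xi,\eta\in H$. $\qquad\Box$

\begin{theorem}\label{generic}
For a generic $P\in\cl X$, the lattice $\Lat{\Alg{P}}$ consists exactly of the projections $Z\in\Lat{B}$ such that
\begin{equation}\label{cond}
P(c)\leq Z\quad\text{or}\quad Z\leq P(d)\qquad\text{for every dividing pair }(c,d).
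\end{equation}
Thus $\Alg{P}$ is the smallest reflexive algebra containing $A\otimes I$ and the spaces $P(c)B(H)P(d)^\bot$, where $(c,d)$ runs over the dividing pairs. If $S$ has no dividing pair, then
$$\Alg{P}=A\otimes I.$$
\end{theorem}
\textbf{Proof} We have $B\subset\Alg{P}$ for all $P\in\cl X$. Together with Lemma \ref{rankone}, this shows that every $Z\in\Lat{\Alg{P}}$ lies in $\Lat{B}$ and satisfies (\ref{cond}).

Conversely, let $P$ belong to the set $\cl G$ of Lemma \ref{cont}, and let $Z\in\Lat{B}$ be a proper projection satisfying (\ref{cond}). Fix unit vectors $\xi\in ZH$ and $\eta\perp ZH$. We must prove that $\rho_{\xi,\eta}(P)=0$.

Let $\cl U$ be a neighbourhood of $P$, and choose $F$ and $\delta$ by Lemma \ref{near}. Put
$$C=\{c\in F: P(c)\not\leq Z\},\qquad D=\{d\in F: Z\not\leq P(d)\}.$$
Then $1\in C$ and $0\in D$, while $0\notin C$ and $1\notin D$. By (\ref{cond}), no pair $(c,d)\in C\times D$ is dividing. So for each such pair there is $\beta(c,d)\in S$ with
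$$\beta(c,d)\not\geq c,\qquad\beta(c,d)\not\leq d.$$
In particular $\beta(c,d)\neq 1$. Both (\ref{hypD}) and (\ref{hypC}) hold. Lemma \ref{key} gives an $(F,\delta)$-extension $Q$ of $P$ and a projection $L$, which is a meet of joins of values of $Q$, such that $Lj=jZ$.

The projection $L_n=w_n^*Lw_n$ is a meet of joins of values of $Q_n$. It is therefore invariant under $\Alg{Q_n}$. By (\ref{back}), $L_n\rightarrow Z$ strongly. For $x\in Ball(\Alg{Q_n})$ we have
$$|\langle x\xi,\eta\rangle|\leq|\langle xL_n^\bot\xi,\eta\rangle|+|\langle xL_n\xi,L_n\eta\rangle|\leq\|L_n^\bot\xi\|+\|L_n\eta\|.$$
Hence $\rho_{\xi,\eta}(Q_n)\rightarrow 0$, while $Q_n\in\cl U$ for large $n$. We have shown that $\rho_{\xi,\eta}$ takes arbitrarily small values in every neighbourhood of $P$. It is continuous at $P$, so $\rho_{\xi,\eta}(P)=0$.

The second assertion follows from the first, from Lemma \ref{rankone} and from the reflexivity of $\Alg{P}$. If there is no dividing pair, then $\Alg{P}=\Alg{\Lat{B}}$, which equals $B$ by Theorem \ref{ampl}. $\qquad\Box$

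\section{Transitive lattices and intersections of nest algebras}

We can now characterize the lattices which have a transitive realization.

\begin{theorem}\label{main}
Let $S$ be a finite or countable lattice with $0\neq 1$. Then $S$ has a realization on $\ell^2$, and the following are equivalent:

(i) $S$ has no dividing pair.

(ii) $S$ has a realization whose algebra contains no rank one operator.

(iii) $S$ has a transitive realization on a Hilbert space of dimension at least two.

(iv) For every unital weak* closed algebra $A$ on a separable Hilbert space $K$, there is a realization $P$ of $S$ on $K\otimes\ell^2$ with $\Alg{P}=A\otimes I$.
\end{theorem}
\textbf{Proof} The first assertion is Theorem \ref{embed} with $A=K=\mathbb C$.

(i)$\Rightarrow$(iv): By Theorems \ref{embed} and \ref{generic}, a generic $P\in\cl X(S,A)$ has both the required properties.

(iv)$\Rightarrow$(iii): Take $A=K=\mathbb C$.

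(iii)$\Rightarrow$(ii): In dimension at least two, no scalar operator has rank one.

(ii)$\Rightarrow$(i): If $(c,d)$ is a dividing pair and $P$ is a realization, then $P(c)\neq 0$ and $P(d)\neq I$. By Lemma \ref{rankone}, $\Alg{P}$ contains a rank one operator. $\qquad\Box$

\medskip

For $3\leq n\leq\aleph_0$, let $S_n$ be the lattice consisting of $0$, $1$ and $n$ pairwise incomparable elements. The image of a realization of $S_3$ is called a \textbf{double triangle}. The next corollary answers Halmos's question.

\begin{corollary}\label{halmos}
Let $3\leq n\leq\aleph_0$ and let $A$ be a unital weak* closed algebra on a separable Hilbert space $K$. There are $n$ pairwise complementary proper subspaces of $K\otimes\ell^2$ whose algebra is $A\otimes I$. In particular, there is a transitive double triangle on $\ell^2$. In dimension at least two, no subspace lattice with fewer than three proper elements is transitive.
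\end{corollary}
\textbf{Proof} Given $c\neq 0$ and $d\neq 1$ in $S_n$, choose $s\notin\{0,1,c,d\}$. Then $s\not\geq c$ and $s\not\leq d$. So $S_n$ has no dividing pair, and Theorem \ref{main} applies. A lattice with at most four elements is a chain or has the form $\{0,a,a',1\}$ with $a,a'$ incomparable. In the first case $(c,0)$ is a dividing pair, where $c$ is the least nonzero element. In the second case $(a,a')$ is one. $\qquad\Box$

\medskip

A double triangle is a union of three nests. We next consider arbitrary nests $\cl N_1,\dots,\cl N_k$ on separable Hilbert spaces, each with at least one proper element. Choose a countable dense subset $T_i\subset\cl N_i$ which contains $0$, $I$ and both members of every jump. Let $S$ be the disjoint union of the chains $T_i$, with their least elements identified and their greatest elements identified. Proper elements of different chains are incomparable in $S$.

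\begin{lemma}\label{complete}
For a generic $P\in\cl X(S,A)$ and every $i$, the restriction of $P$ to $T_i$ extends to a strongly continuous isomorphism of $\cl N_i$ onto a nest on $K\otimes\ell^2$.
\end{lemma}
\textbf{Proof} Fix $i$, and put $H=K\otimes\ell^2$ and $\cl X=\cl X(S,A)$. For $\xi\in H$ and $\varepsilon>0$, let $\cl O(\xi,\varepsilon)$ be the set of $P\in\cl X$ with the following property. There is a chain $0=s_0<s_1<\dots<s_m=1$ in $T_i$ such that, for each $l$, either $s_{l-1}<s_l$ is a jump of $\cl N_i$ or
$$\|(P(s_l)-P(s_{l-1}))\xi\|<\varepsilon.$$
This set is open.

We claim that $P\in\cl O(\xi,\varepsilon)$ whenever $P|_{T_i}$ has a strongly continuous extension to $\cl N_i$. Indeed, every $N\in\cl N_i$ then has a neighbourhood $[s,s']$, with $s,s'\in T_i$, such that $\|(P(s')-P(s))\xi\|<\varepsilon$. Here we take $s=N$ if $N=0$ or if $N$ has an immediate predecessor, and similarly for $s'$. Finitely many of these intervals cover $\cl N_i$. Let $s_0<\dots<s_m$ be their endpoints. If $s_{l-1}<s_l$ is not a jump, then an element strictly between them belongs to one of the intervals, and that interval contains $[s_{l-1},s_l]$. This proves the claim.

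To see that $\cl O(\xi,\varepsilon)$ is dense, let $P\in\cl X$ and let $F\subset S$ be finite. Write
$$F\cap T_i=\{0=c_0<c_1<\dots<c_p=1\}.$$
Let $V=\ell^2$. For each $l$ there is a strongly continuous order preserving map $\pi_l$ from the interval $[c_{l-1},c_l]$ of $\cl N_i$ to the projections of $V$, with $\pi_l(c_{l-1})=0$ and $\pi_l(c_l)=I$. For example, we may identify $V$ with the infinite ampliation of the range of $c_l-c_{l-1}$, and let $\pi_l(N)$ be the ampliation of $N-c_{l-1}$. Define
$$Q(N)=P(c_{l-1})\otimes\pi_l(N)^\bot+P(c_l)\otimes\pi_l(N),\qquad c_{l-1}\leq N\leq c_l.$$
This is a strongly continuous order preserving map on $\cl N_i$. For $s$ in the other chains put $Q(s)=P(s)\otimes I$. All these projections are invariant under $A\otimes I\otimes I$, and $Q(s)=P(s)\otimes I$ for $s\in F$. So $Q|_S$ is an $(F,\delta)$-extension of $P$ for every $\delta$. By the claim, every $Q_n$ belongs to $\cl O(\xi,\varepsilon)$. Density follows from Lemma \ref{near}.

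Thus a generic $P$ belongs to $\cl O(\xi,\varepsilon)$ for all $\varepsilon>0$ and all $\xi$ in a countable dense set, and it satisfies Theorem \ref{embed}(i). Take such $P,\xi,\varepsilon$ and a corresponding chain $(s_l)$. For $N\in\cl N_i$, the union of $\{N\}$ with the intervals $[s_{l-1},s_l]$ which contain $N$ and are not jumps is a neighbourhood of $N$. On its intersection with $T_i$, the function $s\mapsto P(s)\xi$ has oscillation at most $2\varepsilon$. Therefore $P|_{T_i}$ extends to a strongly continuous map $\theta$ from $\cl N_i$ to the projections of $H$.

This map is order preserving. Its range is a strongly compact chain containing $0$ and $I$, and so it is a nest. Finally, let $M<N$ in $\cl N_i$. The interval $[M,N]$ either contains a jump or is densely ordered. In both cases it contains elements $s<s'$ of $T_i$. Hence $\theta(M)\leq P(s)<P(s')\leq\theta(N)$, and $\theta$ is injective. $\qquad\Box$

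\begin{theorem}\label{nests}
Let $\cl N_1,\dots,\cl N_k$ be nests on separable Hilbert spaces, each with at least one proper element. The following are equivalent:

(i) Either $k\geq 3$, or else $k=2$ and it is not the case that one of the two nests has a least proper element while the other has a greatest proper element.

(ii) There are nests $\cl M_i$ isomorphic to $\cl N_i$, acting on a common Hilbert space, such that $\cap_i\Alg{\cl M_i}$ contains no rank one operator.

(iii) For every unital weak* closed algebra $A$ on a separable Hilbert space $K$, there are nests $\cl M_i$ on $K\otimes\ell^2$, isomorphic to $\cl N_i$, such that
$$\Alg{\cl M_1}\cap\dots\cap\Alg{\cl M_k}=A\otimes I.$$
\end{theorem}
\textbf{Proof} (i)$\Rightarrow$(iii): We show that the ordered set $S$ defined above has no dividing pair. Suppose that $(c,d)$ is one. It remains dividing if $c$ is replaced by a smaller nonzero element, or $d$ by a larger element different from $1$. So we may assume that $c\in T_p$ and $d\in T_q$ are proper.

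If $l\notin\{p,q\}$, a proper element of $T_l$ is comparable with neither $c$ nor $d$, which is impossible. Hence $k=2$ and $p\neq q$. No proper element of $T_p$ lies below $d$, so they all lie above $c$. By density, $c$ is the least proper element of $\cl N_p$. In the same way $d$ is the greatest proper element of $\cl N_q$. This contradicts (i).

Now take a generic $P\in\cl X(S,A)$ and let $\cl M_i$ be the nests given by Lemma \ref{complete}. Since $P(T_i)$ is strongly dense in $\cl M_i$, Theorem \ref{generic} gives
$$\cap_i\Alg{\cl M_i}=\Alg{P}=A\otimes I.$$

(iii)$\Rightarrow$(ii): Take $A=K=\mathbb C$.

(ii)$\Rightarrow$(i): If $k=1$ and $M\in\cl M_1$ is proper, then $\Alg{\cl M_1}$ contains $MB(H)M^\bot$. If $k=2$, $M$ is the least proper element of one nest and $N$ is the greatest proper element of the other, then both algebras contain $MB(H)N^\bot$. $\qquad\Box$

\section{Examples}

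In these examples $A$ is an arbitrary unital weak* closed algebra on a separable Hilbert space.

\begin{example}\label{indec}\em
A system of three subspaces is called indecomposable if $0$ and $I$ are the only idempotents which leave all three invariant. A transitive double triangle is an indecomposable system in infinite dimensions. Taking $A=H^\infty$ in Corollary \ref{halmos} gives an indecomposable system which is not transitive. Taking $A$ to be a von Neumann algebra gives three subspaces such that every operator leaving them invariant is reduced by them.
\end{example}

\begin{example}\label{volterra}\em
Two continuous nests satisfy condition (i) of Theorem \ref{nests}. Hence $A\otimes I$ is the intersection of two continuous nest algebras. All continuous nests on separable Hilbert spaces are similar \cite[Chapter 13]{dav}. So, if $\cl V$ is the algebra of the Volterra nest, there is an invertible operator $s$ such that $\cl V\cap s\cl Vs^{-1}$ is similar to $A\otimes I$. The class of intersections of two continuous nest algebras, of which the Fourier binest algebra \cite{kp} is a well known member, is therefore as large as the class of all separably acting unital dual operator algebras.
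\end{example}

\begin{example}\label{onesub}\em
A continuous nest and a nest $\{0,M,I\}$ also satisfy condition (i). So $A\otimes I$ can be cut out of a continuous nest algebra by one further invariant subspace. Two nests of order type $\omega+1$ satisfy (i) as well. A nest of type $\omega+1$ and a nest of the reverse type do not: their algebras have a rank one operator in common, in every relative position.
\end{example}

\begin{example}\label{plane}\em
Let $S$ be the lattice of flats of a finite or countable projective plane, Desarguesian or not. If $S$ had a dividing pair, it would have one consisting of a point $c$ and a line $d$. But there is a point different from $c$ and not on $d$. So $S$ has a transitive realization on $\ell^2$.
\end{example}

\begin{example}\label{pentagon}\em
Let $S=\{0,a,a',c,1\}$ be the pentagon, with $a<a'$ and with $c$ incomparable to both. Its dividing pairs are $(a,c)$ and $(c,a')$, so it has no transitive realization. Take $K=\mathbb C$. By Theorem \ref{generic}, the invariant subspaces of the algebra of a generic realization are $0$, $I$, $P(c)$ and all the subspaces between $P(a)$ and $P(a')$.
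\end{example}

\section{Bimodules implemented by lattice isomorphisms}

If $\theta:\cl L_1\rightarrow\cl L_2$ is a map between subspace lattices, we put
$$Op(\theta)=\{y: \theta(L)^\bot yL=0\;\;\forall L\in\cl L_1\}.$$
This is a weak* closed $\Alg{\cl L_2}-\Alg{\cl L_1}$ bimodule. When $\theta$ is a nest isomorphism, $Op(\theta)$ and $Op(\theta^{-1})$ implement a weak* Morita equivalence \cite{ele3}. For double triangles these two bimodules are subject only to the obvious algebraic relations. The passage to a $2\times 2$ matrix algebra in the proof below is the device used in \cite[Sections 2 and 5]{ele4}.

\begin{theorem}\label{context}
Let $K_1,K_2$ be separable Hilbert spaces and let $A_i\subset B(K_i)$ be unital weak* closed algebras. Let $Y\subset B(K_1,K_2)$ be a weak* closed $A_2-A_1$ bimodule and let $X\subset B(K_2,K_1)$ be a weak* closed $A_1-A_2$ bimodule, with $XY\subset A_1$ and $YX\subset A_2$. Then there are double triangles $\cl L_i$ on $K_i\otimes\ell^2$ and a lattice isomorphism $\theta:\cl L_1\rightarrow\cl L_2$ such that
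$$\Alg{\cl L_i}=A_i\otimes I,\qquad Op(\theta)=Y\otimes I,\qquad Op(\theta^{-1})=X\otimes I.$$
\end{theorem}
\textbf{Proof} The space
$$A=\left(\begin{array}{cc}A_1&X\\ Y&A_2\end{array}\right)$$
is a unital weak* closed algebra on $K_1\oplus K_2$. By Corollary \ref{halmos} there is a realization $P$ of $S_3$ with $\Alg{P}=A\otimes I$. This algebra contains the projections onto $K_1\otimes\ell^2$ and $K_2\otimes\ell^2$. Hence $P(s)=P_1(s)\oplus P_2(s)$, where each $P_i$ is a representation which preserves joins and meets.

The three subspaces $P_i(s)$, $s\neq 0,1$, are pairwise complementary. If one of them were $0$, the other two would equal $I$ and have meet $0$, which is absurd. Similarly none of them is $I$, and it follows that no two are equal. So $P_i$ is a realization. Put $\cl L_i=P_i(S_3)$ and $\theta=P_2\circ P_1^{-1}$. Writing the invariance of $P_1(s)\oplus P_2(s)$ entry by entry, we obtain
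$$A\otimes I=\Alg{P}=\left(\begin{array}{cc}\Alg{\cl L_1}&Op(\theta^{-1})\\ Op(\theta)&\Alg{\cl L_2}\end{array}\right).$$
Comparison of the four entries completes the proof. $\qquad\Box$

\medskip

The choice $X=0$ is always available. This gives the following corollary.

\begin{corollary}\label{bimod}
Every weak* closed bimodule between separably acting unital weak* closed algebras is, after infinite ampliation, of the form $Op(\theta)$ for an isomorphism $\theta$ of double triangles whose algebras are the given ones.
\end{corollary}

\begin{remark}\em
The results of \cite{ele,ele3,ele4} quoted in the introduction on Morita equivalence, rigged modules and compact operators thus have no extension to double triangles.

(i) The weak* rigged modules over $\mathbb C$ are Hilbert spaces \cite{bk2}. With $A_1=A_2=\mathbb C$, however, $Op(\theta)$ can be the ampliation of any separably acting weak* closed operator space. It can also be zero, and then $\theta$ does not implement a spatial Morita equivalence.

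(ii) Weak* Morita equivalent algebras have isomorphic centres \cite[Theorem 3.7]{bk}, whereas both $\mathbb C$ and $\mathbb C\oplus\mathbb C$ occur as algebras of double triangles.

(iii) Three distinct lines of $\mathbb C^2$, tensored with $\ell^2$, give a double triangle with algebra $I_2\otimes B(\ell^2)$, in which the finite rank operators are weak* dense. It is isomorphic to a transitive lattice on $\ell^2$, whose algebra contains no nonzero compact operator.
\end{remark}

\begin{remark}\em
Our lattices are obtained by a category argument, and we give no formula for a transitive double triangle. For an infinite lattice, Theorem \ref{embed} preserves any countable family of prescribed joins and meets, but we do not claim that all joins and meets can be preserved at once. Theorem \ref{nests} achieves completeness for each of finitely many nests. We leave open whether every separably acting complete subspace lattice without a dividing pair is isomorphic to a transitive complete subspace lattice.
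\end{remark}

\end{document}
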